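# Gap labelling beyond the pinwheel: the planar theorem and counterexamples in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moustafa proved that the gap labels of the pinwheel tiling are generated by its patch frequencies. We prove this for every aperiodic planar tiling space of finite local complexity under rigid motions, and show that it fails in every dimension $d\ge3$. We also disprove Bellissard's original gap-labelling conjecture, for translations, in every dimension $d\ge4$. The counterexamples are primitive substitutions whose frequency module has index $\lfloor d/2\rfloor!$ in the group of gap labels. This denominator is the largest possible.

## 1. Introduction

### Setting

Let $d\ge2$ and $G=\mathbb R^d\rtimes J$, where $J$ is trivial or $SO(d)$. In the second case $G=SE(d)$. Tiles are polytopes, possibly with labels or markings that congruences must respect. A *patch* is a nonempty finite set of tiles.

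A *$G$-tiling space* is a compact $G$-invariant set $\Omega$ of tilings of $\mathbb R^d$, with the usual local topology, such that:

- for each $R$ there are finitely many patches of diameter at most $R$, up to $G$ (finite local complexity, FLC);
- no tiling is fixed by a nonzero translation.

Fix a $G$-invariant probability measure $\mu$ on $\Omega$, and give $J$ Haar measure $1$. Then $C(\Omega)\rtimes G$ has the trace $\tau(f)=\int f(T,1)\,d\mu(T)$. Let $\operatorname{freq}(P)$ be the expected number of $G$-copies of the patch $P$ with centroid in $[0,1)^d$. Put
$$\mathrm{Gap}=\tau_*K_0(C(\Omega)\rtimes G),\qquad \mathrm{Freq}=\sum_P\mathbb Z\operatorname{freq}(P).$$
*Gap labelling* is the statement $\mathrm{Gap}=\mathrm{Freq}$.

The group $\mu^t(C(\Xi,\mathbb Z))$ of the canonical transversal $\Xi$ is contained in $\mathrm{Freq}$, and equals it when $G=\mathbb R^d$. For the suspension of a free $\mathbb Z^d$-subshift $X$, gap labelling reads
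$$\tau_*K_0(C(X)\rtimes\mathbb Z^d)=\mu(C(X,\mathbb Z)).$$

### Previous results

For the pinwheel tiling and $G=SE(2)$, Moustafa [M1] split $K_0$ into three summands and treated their traces separately. In [M2] she concluded that $\mathrm{Gap}=\mu^t(C(\Xi,\mathbb Z))=\frac1{264}\mathbb Z[\frac15]$, and asked whether labelling by patch frequencies is a general fact.

For $G=\mathbb R^d$, gap labelling is Bellissard's conjecture [Be]. It holds for $d\le3$ [Be, vE, BKL]. Proofs for all $d$ were published in [BBG, BO, KP], but they rest on an integrality property of the Chern character that is now recognised to be unjustified [ADRS, LRT, Ma].

Liu, Rosenberg and Treviño [LRT] found a four-dimensional substitution where integrality fails, but the discrepancy is torsion and the trace does not see it. They also disproved an equivariant variant for $d\ge4$, and suggested that the conjecture itself might fail. Matui [Ma] proved $\mathrm{Gap}\subset\frac12\mathrm{Freq}$ for $d=4,5$ and left equality open.

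### New results

**Theorem A.** For every $SE(2)$-tiling space and every invariant probability measure, $\mathrm{Gap}=\mathrm{Freq}$.

No substitution, minimality or ergodicity is assumed, and there may be infinitely many rotationally symmetric tilings. In this generality $\mathrm{Freq}$ cannot be replaced by $\mu^t(C(\Xi,\mathbb Z))$; see Example 2.3.

**Theorem B.** There is a minimal, uniquely ergodic $SE(3)$-tiling space, given by a primitive substitution of marked cubes, with $\mathrm{Gap}\not\subset\mathrm{Freq}$.

**Theorem C.** Let $G=\mathbb R^d$ and $k=\lfloor d/2\rfloor$.

1. One always has $\mathrm{Freq}\subset\mathrm{Gap}\subset\frac1{k!}\mathrm{Freq}$.
2. For every $d\ge4$ there is a free, minimal, uniquely ergodic substitution $\mathbb Z^d$-subshift such that $\mathrm{Gap}=\frac1{k!}\mathrm{Freq}$ and $\mathrm{Gap}/\mathrm{Freq}$ is cyclic of order $k!$. Its $SE(d)$-hull has the same two groups.

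Part 1 is a routine consequence of the index theorem (compare [ADRS]). Part 2 is new. It disproves Bellissard's conjecture and shows that Matui's factor $2$ is necessary. For $d=4$ we also give a finite-range Hamiltonian with a spectral gap labelled $1/4\notin\mathrm{Freq}$.

Thus, among $d\ge2$, gap labelling holds for all $SE(d)$-tiling spaces exactly when $d=2$, and for all $\mathbb R^d$-tiling spaces exactly when $d\le3$.

Both counterexamples come from Theorem 3.3. It turns a cycle with integer coefficients of arbitrary sign into the frequency vector of a substitution, while preserving its congruence class.

## 2. The positive results

We use two standard tools.

**(T1)** There is a Thom isomorphism $\mathrm{Th}:K^d(\Omega)\to K_0(C(\Omega)\rtimes\mathbb R^d)$ [C2]. The measured index theorem [C1, MS, DHK] gives
$$\tau_*\mathrm{Th}(\xi)=\pm C_\mu(\mathrm{ch}_{[d]}\,\xi).$$
Here $\mathrm{ch}_{[d]}$ is the component of the Chern character in $\check H^d(\Omega;\mathbb Q)$. If a class is represented along the translation orbits by $a\,dx_1\cdots dx_d$, then $C_\mu$ sends it to $\int a\,d\mu$. For $d=3$ and a unitary $u$ smooth along orbits, $\mathrm{ch}_{[3]}[u]$ is represented by $\pm\frac1{24\pi^2}\operatorname{tr}(u^{-1}du)^3$.

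**(T2)** One has $K_0(C(\Omega)\rtimes G)=K_0^J(C(\Omega)\rtimes\mathbb R^d)$, and the trace of a class is computed after forgetting the $J$-action [Ju]. The map $\mathrm{Th}$ is the product with the Dirac class, which is $\mathrm{Spin}(d)$-equivariant. For $d=2$ it lifts to an isomorphism $K^0_{SO(2)}(\Omega)\cong K_0(C(\Omega)\rtimes SE(2))$ [Ka]. These facts are also set out in [M1, §§4.1, 4.2, 4.5], and they use nothing special to the pinwheel.

Let $T[x,R]$ be the set of tiles of $T$ meeting the closed ball $B_R(x)$. Call an assignment $T\mapsto D(T)\subset\mathbb R^d$ *local* if, for some $R$:

- each $x\in D(T)$ is the centroid of a subpatch of $T[x,R]$;
- whether $x\in D(T)$ depends only on the $G$-class of the pair $(T[x,R],x)$.

By FLC, such sets are uniformly discrete.

**Lemma 2.1.** The expected densities of local sets generate $\mathrm{Freq}$, and $\mathrm{Freq}\subset\mathrm{Gap}$.

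*Proof.* A local set is a disjoint union of finitely many sets, each defined by one class $(P,x)$. The density of such a set is $\operatorname{freq}(P)$ times the size of the orbit of $x$ under the symmetry group of $P$. Conversely, $\operatorname{freq}(P)=\sum_{j\ge1}\operatorname{dens}D_j$, where $D_j$ consists of the points that are centroids of at least $j$ copies of $P$. This sum is finite.

Given a local set $D$, choose a real continuous radial function $\xi$ with small support and $\|\xi\|_2=1$. The kernels $\sum_{x\in D(T)}\xi(y-x)\xi(y'-x)$ define a $J$-invariant projection in $C_c(\Omega\times\mathbb R^d)$ of trace $\operatorname{dens}D$. Apply (T2). ∎

Now let $D(T)$ be the set of centroids of those patches whose tiles have a common point. It is local and relatively dense. Define closed $J$-invariant sets
$$Z=\{T:0\in D(T)\},\qquad \Sigma=\{T:0\text{ is on the boundary of a Voronoi cell of }D(T)\}.$$

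**Lemma 2.2.**

(a) If $\kappa\in\check H^d(\Omega;\mathbb Z)$ restricts to zero on $\Sigma$, then $C_\mu(\kappa)\in\mathrm{Freq}$.

(b) If $J$ is trivial or $d=2$, then $\dim(\Sigma/J)\le d-1$.

*Proof.* (a) Rescaling the open Voronoi cells radially identifies $\Omega\setminus\Sigma$ with $Z\times\mathbb R^d$. So $\kappa$ comes from an element $f$ of
$$\check H^d(\Omega,\Sigma)=H^d_c(Z\times\mathbb R^d)=C(Z,\mathbb Z).$$
Along the orbit of $T$ it is represented by bump forms of integral $f(T-x)$ at the points $x\in D(T)$. As $J$ is connected, $f$ is $J$-invariant. As $Z$ is compact, $f$ depends only on the pointed patch of some fixed radius. Its level sets therefore define local sets, and Lemma 2.1 applies.

(b) Suppose $J$ is trivial. There are finitely many proper Voronoi faces $E$ up to translation. By FLC, the set $Z_E$ of tilings having $E$ as a Voronoi face is compact and totally disconnected. The maps $(T,x)\mapsto T-x$ are injective on $Z_E\times\operatorname{relint}E$, and their images cover $\Sigma$. So $\Sigma$ is a countable union of compact sets of dimension at most $d-1$, and the countable sum theorem for dimension applies.

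For $J=SO(2)$, apply the same argument in $\Sigma/J$ to open half-edges, running from a Voronoi vertex to the midpoint of an edge. No nontrivial motion preserves such a directed segment. The vertices and midpoints contribute a compact subset of $\Sigma/J$, which is totally disconnected by FLC. ∎

**Proof of Theorem A.** By (T1) and (T2), $\mathrm{Gap}$ is generated by the numbers $C_\mu(c_1(\det E))$, where $E$ is an $SO(2)$-equivariant vector bundle on $\Omega$.

If a nontrivial rotation about $0$ fixes $T$, it preserves the patch of tiles containing $0$. That patch then has centroid $0$, so $T\in Z$. Hence $SO(2)$ acts freely on $\Sigma$, and $\det E|_\Sigma$ descends to $\Sigma/SO(2)$. It is trivial there by Lemma 2.2(b). Lemma 2.2(a) gives $\mathrm{Gap}\subset\mathrm{Freq}$, and Lemma 2.1 gives the converse. ∎

**Proof of Theorem C(1).** The class $k!\,\mathrm{ch}_{[d]}\xi$ comes from integral cohomology. For $d=2k$ it is a Newton polynomial in the Chern classes. For $d=2k+1$ it is $\pm c_{k+1}$ of the corresponding bundle on the suspension, where cup products vanish. By Lemma 2.2(b), $\check H^d(\Sigma;\mathbb Z)=0$. Now apply (T1) and Lemmas 2.2(a) and 2.1. ∎

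**Example 2.3.** Label the unit squares of the plane by the product of two Sturmian sequences of slopes $\alpha,\alpha'$, with $1,\alpha,\alpha',\alpha\alpha'$ rationally independent. Cut every square along the same diagonal, and take the $SE(2)$-hull.

Sturmian word frequencies are invariant under reversal, so upper and lower triangles contribute equally to each cylinder set of $\Xi$. Therefore
$$\mu^t(C(\Xi,\mathbb Z))=2(\mathbb Z+\mathbb Z\alpha+\mathbb Z\alpha'+\mathbb Z\alpha\alpha').$$
This group does not contain $1$. But $1$ is the density of the centres of the squares, so $1\in\mathrm{Gap}$.

## 3. Prescribing the frequencies of a substitution

### 3.1 The data

We assume the following data. The two instances we need are described at the beginnings of §4 and §5.

**(D1)** A group $\Gamma$ acts on $\mathbb R^d$ by maps $x\mapsto\bar\gamma x+b_\gamma$, with $b_\gamma\in\mathbb Z^d$ and $\bar\gamma\in SO(d)$ diagonal. An element preserving a face of the unit cubical grid fixes that face pointwise. Some element $z\ne1$ acts trivially on $\mathbb R^d$.

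**(D2)** $F$ is a free $\Gamma$-set with an equivariant surjection $\pi:F\to\mathbb Z^d$. We fix $f_0\in\pi^{-1}(0)$.

**(D3)** For some integer $L\ge1$ there is a normal subgroup $\Lambda=\{\ell_v:v\in L\mathbb Z^d\}\cong L\mathbb Z^d$, where $\ell_v$ acts on $\mathbb R^d$ as translation by $v$. Thus $\gamma\ell_v\gamma^{-1}=\ell_{\bar\gamma v}$.

**(D4)** There is a map $F\times\mathbb Z^d\to F$, written $f*x$, such that
$$\pi(f*x)=\pi f+x,\quad f*0=f,\quad \gamma(f*x)=(\gamma f)*(\bar\gamma x),\quad f*(x+v)=\ell_v(f*x)$$
for $v\in L\mathbb Z^d$. Every set $f*\mathbb Z^d$ is a $\Gamma$-translate of $s_0:=f_0*\mathbb Z^d$.

A *pattern* is a subset of $F$ on which $\pi$ is injective. A *configuration* is a pattern $s$ with $\pi s=\mathbb Z^d$, and $s(x)$ denotes its element over $x$.

Let $\tilde B$ be the cubical complex with one cell for each pattern lying exactly over the vertex set of a grid face. By (D1) and (D2), $\Gamma$ acts freely on the cells. The quotient $B=\tilde B/\Gamma$ is a complex of the kind used by Anderson and Putnam [AP]. We call its $d$-cells *types*. They inherit the orientation of $\mathbb R^d$.

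The group $V=H_d(B;\mathbb Z)$ consists of finite integer combinations of types. Write $|m|$ for the signed sum of the coefficients of $m$. We use two kinds of elements of $V$.

- The configuration $s_0$ is $\Lambda$-periodic. One period gives $\beta\in V$, with $|\beta|=L^d$.
- If $s$ differs from $s_0$ at finitely many sites, the difference $[s]-[s_0]$ of their sums of $d$-cells is a finite cycle in $\tilde B$. Its image $\delta(s)\in V$ has $|\delta(s)|=0$.

**Lemma 3.1.** The natural map $V\to H_d(\Gamma;\mathbb Z)$ is onto, and its kernel is generated by the $\delta(s)$. It sends $\beta$ to the image of the fundamental class of $\Lambda$.

*Proof.* The group $\mathbb Z[\pi^{-1}x]$ has a basis consisting of $s_0(x)$ and the differences $f-s_0(x)$ with $f\neq s_0(x)$. The chains over a face $Q$ form the tensor product of these groups over the vertices of $Q$. The boundary map applies the augmentation at the discarded vertices.

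Write the product basis as $[Q;P]$, where $P$ is a pattern disjoint from $s_0$ with $\pi P\subset Q$. It records the factors of the form $f-s_0(x)$. Then $\partial[Q;P]=\sum\pm[Q';P]$, summed over the facets $Q'$ containing $\pi P$. So $C_*(\tilde B)$ is a direct sum of complexes indexed by $P$.

The summand $P=\emptyset$ is the chain complex of $\mathbb R^d$. Any other summand is a tensor product of $d$ complexes, one for each coordinate. If the coordinate takes two values on $\pi P$, the factor is $\mathbb Z$ in degree $1$. Otherwise it is a surjection $\mathbb Z^2\to\mathbb Z$ from degree $1$ to degree $0$. The homology of the summand is thus $\mathbb Z$, in degree $d$, with generator
$$\sum_{\dim Q=d,\ Q\supset\pi P}[Q;P]=\sum_{P'\subset P}(-1)^{\#(P\setminus P')}\big([s_{P'}]-[s_0]\big).$$
Here $s_{P'}$ is $s_0$ overwritten by $P'$.

Hence $\tilde B$ has no reduced homology below degree $d$, and $H_d(\tilde B)$ is generated by the cycles $[s]-[s_0]$. Hopf's exact sequence
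$$H_d(\tilde B)\to H_d(B)\to H_d(\Gamma)\to0$$
[Br, §II.5] gives the first assertion. The second holds because $s_0$ is a $\Lambda$-equivariant copy of $\mathbb R^d$ in $\tilde B$. ∎

### 3.2 Inflation

For $N\ge1$ put
$$\lambda=2LN+1,\qquad A=[-LN,LN]^d\cap\mathbb Z^d,$$
$$\Phi(f)=\ell_{(\lambda-1)\pi f}\,f,\qquad \phi(\gamma)=\ell_{(\lambda-1)b_\gamma}\,\gamma.$$
By (D3), $\phi$ is an endomorphism of $\Gamma$ and $\Phi(\gamma f)=\phi(\gamma)\Phi(f)$. Also $\phi(z)=z$ and $\phi(\ell_v)=\ell_{\lambda v}$.

A *block rule* $\sigma$ assigns to each $f\in F$ a pattern $\sigma(f)$ over $\lambda\pi f+A$, with $\sigma(\gamma f)=\phi(\gamma)\sigma(f)$. The boxes $\lambda x+A$ partition $\mathbb Z^d$, so $\sigma$ extends to patterns by taking unions.

If $p$ is a $d$-cell over a cube $Q$, its *supertile* is the part of $\sigma(p)$ over $\lambda Q$. The types of its $\lambda^d$ cubes depend only on the type of $p$. Counting them defines the substitution matrix $M$. This matrix preserves $V$, because the pattern over an inflated face depends only on the pattern over that face.

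The *standard rule* is $\sigma_N(f)=\Phi(f)*A$. Let $M_N$ be its matrix.

**Lemma 3.2.** One has $M_N=\sum_{j=0}^dN^jM^{(j)}$, with the $M^{(j)}$ independent of $N$. Moreover $M^{(0)}=\mathrm{id}$ and $M^{(d)}m=2^d|m|\beta$.

*Proof.* In each coordinate, $\lambda Q$ consists of $LN$ unit intervals in one block, one interval joining two blocks, and $LN$ intervals in the next block.

Sort the unit cubes of $\lambda Q$ by the set of coordinates in which they use the joining interval and, in the other $j$ coordinates, by their side and their position modulo $L$ within the block. Each class has $N^j$ cubes. Their vertices have the form $\Phi(f)*x$, where $f\in p$ and $x\bmod L$ are determined by the class. By (D4), the cubes of a class are $\Lambda$-translates of one cell independent of $N$.

The single cube with $j=0$ is a $\Lambda$-translate of $p$. The cubes with $j=d$ fill $2^d$ boxes of side $LN$, each lying in a $\Gamma$-translate of $s_0$. They contribute $2^dN^d\beta$. ∎

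To obtain tilings, choose a representative cell of each type, mark its cube with the standard frame, and transport the marks by $\Gamma$. A configuration $s$ then gives a tiling $T_s$ by unit cubes, labelled by types and marked with frames. These tilings have the following rigidity property.

**(R)** A rigid motion taking a box of tiles of $T_s$ to a box of tiles of $T_{s'}$ is induced by a unique $\gamma\in\Gamma$ taking the first pattern to the second.

For one tile this holds by construction. Adjacent tiles share a vertex, so they give the same $\gamma$ by freeness.

Boxes of tiles have no nontrivial symmetries. Indeed, a symmetry fixes the centre of the box, hence a vertex by (D1), hence an element of $F$.

Below, $G=SE(d)$. We may instead take $G=\mathbb R^d$ when all $\bar\gamma=1$.

### 3.3 The realisation theorem

Let $s_*$ be $s_0$ with $f_0$ replaced by $zf_0$, and put $\delta_*=\delta(s_*)$.

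**Theorem 3.3.** Let $W\subset V\otimes\mathbb Q$ be a finite-dimensional subspace that is spanned by $\beta$ and some of the $\delta(s)$, contains $\delta_*$, and is invariant under every $M_N$. Let $m_0\in V\cap W$ and let $r\ge1$ be an integer.

Then there are $m\in m_0+rV$, an integer $\lambda\equiv1\pmod{2L}$, and a primitive substitution with inflation $\lambda$, with the following properties.

- Its tilings have the form $gT_s$ with $g\in G$, and they form a minimal, uniquely ergodic $G$-tiling space.
- The vector of type frequencies is $m/|m|$.
- $\mathrm{Freq}\subset\frac1{|m|}\mathbb Z[1/\lambda]$.

*Proof.* **Step 1: choice of $m$.** Choose a basis $\delta_j=\delta(s_j)$ of $\{w\in W:|w|=0\}$. Choose a multiple $S$ of $L$ so large that $s_*$ and each $s_j$, after a $\Lambda$-translation, differ from $s_0$ only inside $(0,S)^d$.

For a type $t$, put $\nu(t)=1$ if $t$ has a representative over $[0,1]^d$ containing $f_0$, and $\nu(t)=0$ otherwise. Extend $\nu$ linearly. Then $\nu(\beta)>0$.

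Add to $m_0$ first large multiples of the $r\delta_j$, and then a large multiple of $r\beta$. This gives $m\in m_0+rV$ with
$$m=a\beta+\sum_jb_j\delta_j,\qquad a>0,\quad b_j>0,\quad \nu(m)>(2S)^d\sum_jb_j.\tag{1}$$

**Step 2: making $m$ an eigenvector.** The vector $\lambda^dm-M_Nm$ lies in $W$ and has coefficient sum zero. So there are unique rational numbers $n_j=n_j(N)$ with
$$\lambda^dm-M_Nm=\nu(m)\Big(N\delta_*+\sum_jn_j\delta_j\Big).\tag{2}$$
By Lemma 3.2, $n_j(N)$ is a polynomial with rational coefficients and **no constant term**. Since $|m|=aL^d$, its leading term is $(2L)^db_jN^d/\nu(m)$.

Fix $N$ sufficiently large and sufficiently divisible. Then the $n_j$ are positive integers, and (1) gives
$$N+\sum_jn_j<\lfloor LN/S\rfloor^d.$$

The block $\sigma_N(f_0)$ is the part of $s_0$ over $A$. Its positive orthant $[0,LN]^d$ contains $\lfloor LN/S\rfloor^d$ *slots* $Sx+[0,S]^d$, with $x\in\mathbb Z^d$. Using $\Lambda$-translations, perform the modification $s_*$ in $N$ slots and the modification $s_j$ in $n_j$ slots, all slots being distinct. At least one slot stays empty.

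Call the result $\sigma(f_0)$. Put $\sigma(\gamma f_0)=\phi(\gamma)\sigma(f_0)$, and let $\sigma=\sigma_N$ outside $\Gamma f_0$. This is a block rule.

No unit cube meets two modifications. The supertile of a cell $p$ over $Q$ is affected exactly when some $\gamma$ satisfies $\gamma f_0\in p$ and $\gamma[0,1]^d=Q$. By (D1) and freeness there is at most one such $\gamma$. Therefore
$$Mt=M_Nt+\nu(t)\Big(N\delta_*+\sum_jn_j\delta_j\Big),$$
and (2) gives $Mm=\lambda^dm$.

**Step 3: primitivity.** The matrix $\lambda^{-d}M$ is nonnegative with column sums $1$. Every supertile contains an unmodified period of a $\Gamma$-translate of $s_0$, so some row has all entries at least $\lambda^{-d}$. Hence $\lambda^{-d}M$ contracts the $\ell^1$-norm of vectors with coefficient sum zero by the factor $1-\lambda^{-d}$. It follows that
$$(\lambda^{-d}M)^nt\longrightarrow m/|m|\quad\text{for every type }t.$$
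So $m\ge0$. Since $Mm=\lambda^d m$, the finite support of $m$ is closed under substitution. The displayed limit shows that the substitution is primitive on this support.

Call $s$ *legal* if each of its finite subpatterns occurs, up to $\Gamma$, in an iterated supertile of one of these types. Let $\Omega=\{gT_s:g\in G,\ s\text{ legal}\}$. As for any primitive substitution, $\Omega$ is compact and minimal, and for each $n$ every legal $s$ has the form $\gamma\sigma^n(s')$ with $s'$ legal. The types have uniform frequencies $m/|m|$.

**Step 4: all frequencies.** Let $P$ be a box of tiles, with one tile distinguished. For a cell $p$ over $Q$, the pattern $\sigma^n(p)$ covers the $(\lambda^n-1)/2$-neighbourhood of $\lambda^nQ$. So, for large $n$, the number of copies of $P$ whose distinguished tile lies in a given $n$-supertile depends only on the type $t$ of that supertile. Call this integer $c_t$. Then $P$ has uniform frequency
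$$\lambda^{-nd}\sum_tc_t\,m_t/|m|\ \in\ \tfrac1{|m|}\mathbb Z[1/\lambda].$$
These frequencies determine the invariant measure, which is therefore unique. Sorting the copies of an arbitrary patch by their bounding boxes expresses its frequency as an integer combination of box frequencies.

**Step 5: aperiodicity.** Suppose $s$ is legal and $T_s$ has a period $v\ne0$. By (R), $\gamma s=s$ for some $\gamma$ with $\bar\gamma=1$ and $b_\gamma=v$. This $\gamma$ commutes with $\Lambda$. Fix $n$ with $\lambda^n>\|v\|_\infty$.

Replacing $s$ by a $\Gamma$-translate changes only the signs of the coordinates of $v$. By primitivity and $\nu(m)>0$, we may therefore assume that $s=\sigma^n(s')$, where $s'$ contains the positive orthant of $\sigma(f_0)$. Inverting $\gamma$ if necessary, assume $v_i>0$ for some $i$.

Compare an empty slot with a slot carrying $s_*$. This gives elements
$$f,\quad f',\quad \ell f,\quad z\ell f'\ \in s',\qquad\text{with }\ell\in\Lambda,\ \ \pi f'=\pi f+e_i.$$
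Choose $h\in\sigma^n(f)$ such that $\pi h+v$ lies in the box of $\sigma^n(f')$. Since $\gamma h\in s$, we have $\gamma h\in\sigma^n(f')$.

Put $\ell'=\phi^n(\ell)\in\Lambda$. Then $\ell'h\in\sigma^n(\ell f)\subset s$, so $\ell'\gamma h=\gamma\ell'h\in s$. Also $z\ell'\gamma h\in\sigma^n(z\ell f')\subset s$. These are two distinct elements of $s$ over the same site, a contradiction. ∎

## 4. Proof of Theorem C(2)

Let $d\ge4$, $k=\lfloor d/2\rfloor$ and $q=k!$. Let $\Gamma$ be the central extension of $\mathbb Z^d$ by $\langle z\rangle\cong\mathbb Z/q$ with generators $g_1,\dots,g_d$ and relations
$$g_ig_j=z^{\theta_{ij}}g_jg_i.$$
Here $\theta_{2j-1,2j}=-\theta_{2j,2j-1}=1$ for $1\le j\le k$, and all other $\theta_{ij}$ vanish.

Let $\Gamma$ act on $\mathbb R^d$ by translations through $\mathbb Z^d$. Take
$$F=\Gamma,\quad f_0=1,\quad L=q,\quad \Lambda=\langle g_1^q,\dots,g_d^q\rangle,\quad f*x=fg_1^{x_1}\cdots g_d^{x_d}.$$
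The subgroup $\Lambda$ is central, and (D1)–(D4) hold.

There are finitely many types, and $H_d(\Gamma;\mathbb Q)=H_d(\mathbb Z^d;\mathbb Q)=\mathbb Q$. By Lemma 3.1, $W=V\otimes\mathbb Q$ satisfies the hypotheses of Theorem 3.3.

The extension will force a projection of trace $q^{-k}$, while homology forces only the denominator $q^{k-1}$. Differences of this kind between K-theory and cohomology are familiar from the topological period–index problem [AW].

**Lemma 4.1.** There is $m_0\in V$ with $|m_0|=q^{k-1}$.

*Proof.* The composite $V\to H_d(\Gamma)\to H_d(\mathbb Z^d)=\mathbb Z$ is induced by the projection $B\to\mathbb T^d$, so it is $m\mapsto|m|$. By Lemma 3.1 it suffices to find a class in $H_d(\Gamma;\mathbb Z)$ with image $q^{k-1}$.

Put $Y=\mathbb T^d\times\mathbb{CP}^\infty$ and $\omega=\sum_{j=1}^kdx_{2j-1}\wedge dx_{2j}$. Let $\xi$ generate $H^2(\mathbb{CP}^\infty;\mathbb Z)$. Let $E\to Y$ be the circle bundle with Euler class $q\xi-\omega$.

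The boundary map $\pi_2(Y)\to\pi_1(S^1)$ is multiplication by $\pm q$. Hence $E$ is aspherical. Its fundamental group is that of the circle bundle over $\mathbb T^d$ with Euler class $-\omega$, modulo the $q$-th power of the fibre. This group is $\Gamma$, so $E$ is a $K(\Gamma,1)$.

Define $\psi\in\operatorname{Hom}(H^d(Y;\mathbb Z),\mathbb Z)=H_d(Y;\mathbb Z)$ by
$$\psi(\alpha\,\xi^j)=q^{k-1-j}\int_{\mathbb T^d}\alpha\,\omega^j,\qquad \alpha\in H^{d-2j}(\mathbb T^d;\mathbb Z),\quad 0\le j\le k.$$
The values are clearly integers for $j<k$. They are integers for $j=k$ because $\omega^k=k!\,dx_1\cdots dx_{2k}$.

By its definition, $\psi$ vanishes on $(q\xi-\omega)H^{d-2}(Y)$. So its cap product with the Euler class is zero. By the Gysin sequence, $\psi$ lifts to $H_d(E;\mathbb Z)$. Its image in $H_d(\mathbb T^d)$ is $\psi(dx_1\cdots dx_d)=q^{k-1}$. ∎

Apply Theorem 3.3 with this $m_0$, with $r=q^k$ and $G=\mathbb R^d$. The tilings $T_s$ with $s$ legal form a free, minimal, uniquely ergodic $\mathbb Z^d$-subshift $X$. We have $|m|=q^{k-1}n$ with $n\equiv1\pmod q$, and $\lambda\equiv1\pmod q$. Thus
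$$\mathrm{Freq}\subset q^{1-k}\,\mathbb Z\big[\tfrac1{n\lambda}\big],\qquad \gcd(n\lambda,q)=1.\tag{3}$$

**Lemma 4.2.** $C(X)\rtimes\mathbb Z^d$ contains a projection of trace $q^{-k}$.

*Proof.* Define $a_i(x)\in\mathbb Z/q$ by $s(x+e_i)=s(x)g_iz^{a_i(x)}$. It depends only on the type of the tile $x+[0,1]^d$. Computing $s(x+e_i+e_j)$ in two ways gives
$$\theta_{ij}+a_i(x)+a_j(x+e_i)=a_j(x)+a_i(x+e_j).$$
Let $\zeta=e^{2\pi\sqrt{-1}/q}$. The operators
$$(U_i\varphi)(x)=\zeta^{-a_i(x)}\varphi(x+e_i)$$
on $\ell^2(\mathbb Z^d)$ define unitaries in $C(X)\rtimes\mathbb Z^d$ with $U_iU_j=\zeta^{\theta_{ij}}U_jU_i$. A monomial $U_1^{v_1}\cdots U_d^{v_d}$ with $v\ne0$ is a function times a nontrivial shift, so it has trace zero.

We obtain a trace-preserving homomorphism $\mathcal A^{\otimes k}\to C(X)\rtimes\mathbb Z^d$, where $\mathcal A$ is the rotation algebra of angle $1/q$ with its canonical trace.

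The algebra $\mathcal A$ has a projection of trace $1/q$, given by Rieffel's construction [Ri]. Alternatively, $\mathcal A$ is the section algebra of an $M_q(\mathbb C)$-bundle over $\mathbb T^2$. The bundle of rank-one projections has simply connected fibre $\mathbb{CP}^{q-1}$, so it has a section. Take the $k$-th tensor power of this projection. ∎

By (3), an integer multiple $jq^{-k}$ can lie in $\mathrm{Freq}$ only if $q\mid j$. So $\mathrm{Gap}/\mathrm{Freq}$ has at least $q$ elements. By part 1 it is a subgroup of $q^{-1}\mathrm{Freq}/\mathrm{Freq}$. The latter group is cyclic of order at most $q$, since $\mathrm{Freq}\subset\mathbb Q$. Hence $\mathrm{Gap}=q^{-1}\mathrm{Freq}$, with index $q=k!$.

Finally, all frames within one of these tilings are parallel. So the $SE(d)$-hull is the induced space $SE(d)\times_{\mathbb R^d}\Omega$, and it has the same frequencies. Its crossed product is $(C(\Omega)\rtimes\mathbb R^d)\otimes\mathcal K(L^2(SO(d)))$ with the trace $\tau\otimes\mathrm{Tr}$, so it has the same gap labels. This proves Theorem C. ∎

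### A Hamiltonian with a forbidden label

Take $d=4$, so $q=2$. By (3), no element of $\mathrm{Freq}$ has denominator divisible by $4$ in lowest terms. Write $U_j=C_j+iS_j$ with $C_j,S_j$ self-adjoint, and put
$$h_1=C_1+C_2+iS_1S_2,\qquad h_2=C_3+C_4+iS_3S_4,\qquad H=h_1+h_2.$$
Then $H$ is a self-adjoint hopping operator of finite range.

The three terms of $h_1$ anticommute, so $h_1^2=1+C_1^2C_2^2$. Likewise $h_2^2=1+C_3^2C_4^2$. Thus $h_1$ and $h_2$ are commuting operators with spectra in $\pm[1,\sqrt2]$. Consequently $H$ has no spectrum in $(-2,1-\sqrt2)$, and its spectral projection below this gap is
$$\tfrac14(1-\operatorname{sgn}h_1)(1-\operatorname{sgn}h_2).$$

We have $\operatorname{sgn}h_j=h_j(h_j^2)^{-1/2}$. So these two operators and their product are norm limits of combinations of monomials in the $U_i$ having some odd exponent. All three therefore have trace zero. The integrated density of states in the gap is $1/4\notin\mathrm{Freq}$.

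## 5. Proof of Theorem B

The Chern character of a three-dimensional complex is integral, so the mechanism here is different. It comes from the spinors in the equivariant Thom isomorphism, through a version of 't Hooft's fractional topological charge on a twisted torus [tH].

### 5.1 The data

Let $\Delta\cong(\mathbb Z/2)^2$ be the group of diagonal matrices in $SO(3)$. Put
$$\Gamma=\big((2\mathbb Z)^3\rtimes\Delta\big)\times\mathbb Z,\qquad F=\mathbb Z^3\times\Delta\times\mathbb Z.$$
An element $\gamma=(b,\rho,n)$ acts on $\mathbb R^3$ by $x\mapsto\rho x+b$, and on $F$ by
$$(x,\rho',h)\mapsto(\rho x+b,\ \rho\rho',\ h+n).$$
Let $z$ generate the last factor of $\Gamma$. Take $f_0=(0,1,0)$, $L=2$, $\Lambda=(2\mathbb Z)^3$, and $(x,\rho',h)*x'=(x+x',\rho',h)$.

The action preserves lattice points modulo $2$, which gives (D1). Conditions (D2)–(D4) are immediate.

We claim that every $m_0\in V$ lies in a subspace $W$ as in Theorem 3.3. The group
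$$H_3(\Gamma;\mathbb Q)=(\wedge^3\mathbb Q^3)_\Delta\oplus(\wedge^2\mathbb Q^3)_\Delta=\mathbb Q$$
is spanned by the class of $\Lambda$. By Lemma 3.1, $m_0$ is therefore a rational combination of $\beta$ and finitely many $\delta(s_j)$. Include $s_*$ among the $s_j$.

Here $\sigma_N$ simply repeats each symbol $(\rho',h)$ over a block. So $M_N\beta=\lambda^3\beta$, $M_N\delta(s)=\delta(\sigma_Ns)$, and a composite of standard rules is standard. Let $W$ be the span of $\beta$, the $\delta(s_j)$, and all the $M_N\delta(s_j)$. It is invariant under every $M_N$, and it is finite-dimensional by Lemma 3.2. This proves the claim.

### 5.2 A half-integral cycle

Identify $S^3=SU(2)$ with the unit quaternions, and write $\hat\rho\in SU(2)$ for either lift of $\rho\in SO(3)$. Let $\gamma=(b,\rho,n)$ act on $S^3$ by
$$w\mapsto(-1)^n\hat\rho\,w\,\hat\rho^{-1}.$$
These maps are diagonal sign matrices in $SO(4)$. They preserve the volume form $\eta$ of total mass $1$, and the cell structure of $S^3$ with $16$ orthants.

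Choose an equivariant cellular map $w:\tilde B\to S^3$ that is Lipschitz on cells. It can be built one orbit of cells at a time, because $\Gamma$ acts freely on the cells of $\tilde B$ and the $j$-skeleton of $S^3$ is $(j-1)$-connected. For a type $t$, put
$$y(t)=\int_tw^*\eta\ \in\ \tfrac1{16}\mathbb Z,$$
and extend $y$ linearly.

**Lemma 5.1.** There is $m_0\in V$ with $y(m_0)\in\frac12+\mathbb Z$.

*Proof.* Define a homomorphism $\mathbb Z^3\to\Gamma$ by sending the basis vectors to the commuting elements
$$\rho_1=\operatorname{diag}(1,-1,-1),\qquad \rho_2=\operatorname{diag}(-1,1,-1),\qquad z.$$
By the proof of Lemma 3.1, $\tilde B$ has no reduced homology below degree $3$. So there is an augmentation-preserving chain map $a:C_*(\mathbb R^3)\to C_*(\tilde B)$, equivariant for this homomorphism, where $\mathbb Z^3$ acts on $\mathbb R^3$ by translations.

Put $Q=[0,1]^3$. The image $m_0$ of $a(Q)$ in $C_3(B)$ is a cycle, since opposite faces cancel. We have $y(m_0)=\int_{w_*a(Q)}\eta$.

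Modulo $\mathbb Z$, the integral $\int_{a'(Q)}\eta$ is the same for all equivariant augmentation-preserving chain maps $a':C_*(\mathbb R^3)\to C_*(S^3)$. Indeed, two such maps $a',a''$ are related in degrees at most $2$ by an equivariant chain homotopy $\mathcal H$. Then $(a'-a''-\mathcal H\partial)Q$ is an integral $3$-cycle. Moreover $\eta$ has integral zero on $\mathcal H\partial Q$, because opposite faces cancel.

We may therefore compute $y(m_0)$ modulo $\mathbb Z$ from any equivariant smooth map $w':\mathbb R^3\to S^3$. Replacing $w'$ by an equivariant cellular approximation does not change $\int_Qw'^*\eta$, by Stokes' theorem.

Let $\mathbf n(x_1,x_2)$ be the imaginary unit quaternion in the direction of the nowhere vanishing vector
$$(\cos\pi x_2,\ \cos\pi x_1,\ \sin\pi x_1\sin\pi x_2).$$
Translation by $e_i$ changes $\mathbf n$ to $\rho_i\mathbf n$, for $i=1,2$. Hence
$$w'(x)=\cos\pi x_3+\sin\pi x_3\;\mathbf n(x_1,x_2)$$
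is equivariant.

On $\mathbb R^2/(2\mathbb Z)^2$, the regular value $(0,0,1)$ of $\mathbf n$ has the two preimages $(\frac12,\frac12)$ and $(\frac32,\frac32)$. They have the same sign by equivariance, so $\mathbf n$ has degree $\pm2$. The four unit squares contribute equally, so each covers $\pm\frac12$ of $S^2$. On $Q$, the map $w'$ is the suspension of $\mathbf n$. Thus $\int_Qw'^*\eta=\pm\frac12$. ∎

Apply Theorem 3.3 with this $m_0$, with $r=16$ and $G=SE(3)$. We obtain $\Omega$ and $m$ with
$$y(m)\in\tfrac12+\mathbb Z,\qquad \mathrm{Freq}\subset\tfrac1{|m|}\mathbb Z[1/\lambda],\qquad \lambda\text{ odd}.$$
Therefore $y(m)/|m|\notin\mathrm{Freq}$. It remains to show that this number is a gap label.

### 5.3 The K-theory class

Let $h:\tilde B\to\mathbb R$ interpolate the last coordinate of $F$ multilinearly on each cube. Put
$$u_0=e^{\pi ih}\,w:\tilde B\to U(2).$$
The two signs $(-1)^n$ cancel, so $u_0\circ\gamma=\hat\rho\,u_0\,\hat\rho^{-1}$ for $\gamma=(b,\rho,n)$.

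Write $T\in\Omega$ as $\rho(T_s-x)$ with $\rho\in SO(3)$ and $x\in\mathbb R^3$. Let $s(x)\in\tilde B$ be the point over $x$ in the sheet defined by $s$, and set
$$u(T)=\hat\rho\,u_0(s(x))\,\hat\rho^{-1}.$$
By (R), this is well defined and continuous. It is an $SO(3)$-invariant unitary in $C(\Omega)\otimes M_2(\mathbb C)$, where $SO(3)$ acts on $M_2(\mathbb C)$ by conjugation.

The Dirac class in $KK_1^{SU(2)}(C(\Omega),C(\Omega)\rtimes\mathbb R^3)$ is carried by the module $(C(\Omega)\rtimes\mathbb R^3)\otimes\mathbb C^2$. Tensor it with a second spinor factor $\mathbb C^2$, on which $M_2(\mathbb C)$ acts. Now $-1\in SU(2)$ acts trivially, so we obtain a class in
$$KK_1^{SO(3)}\big(C(\Omega)\otimes M_2(\mathbb C),\ C(\Omega)\rtimes\mathbb R^3\big).$$
Its product with $[u]$ lies in $K_0^{SO(3)}(C(\Omega)\rtimes\mathbb R^3)$, and becomes $\pm\mathrm{Th}[u]$ when the action is forgotten. By (T2), $\tau_*\mathrm{Th}[u]\in\mathrm{Gap}$.

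The unitary $u$ is Lipschitz along translation orbits. The formula in (T1) still applies to it, by mollifying along $\mathbb R^3$ and using bounded convergence. The scalar factor $e^{\pi ih}$ does not contribute to $\operatorname{tr}(u^{-1}du)^3$, and
$$\tfrac1{24\pi^2}\operatorname{tr}(w^{-1}dw)^3=\pm w^*\eta.$$
So a tile of type $t$ contributes $y(t)$, up to one overall sign, and
$$\tau_*\mathrm{Th}[u]=\pm\sum_t\frac{m_t}{|m|}\,y(t)=\pm\frac{y(m)}{|m|}\notin\mathrm{Freq}.$$
This proves Theorem B. ∎
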